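# The symmetric travelling salesman polytope has diameter two for all large $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grötschel and Padberg conjectured in 1985 that the symmetric travelling salesman polytope has diameter two. The best known upper bound is four, due to Rispoli and Cosares. Kafer, Pashkovich and Sanità proved the relaxation of the conjecture in which edges are replaced by circuit steps. We prove the conjecture itself for all sufficiently large numbers $n$ of cities. In fact, any two tours have $n^{(1-o(1))n}$ common neighbours.

## 1. Introduction

A *tour* is the edge set of a Hamiltonian cycle of $K_n$. Let $P_n$ be the convex hull of the characteristic vectors $\chi(T)$ of all tours. Two tours are *adjacent* if they span an edge of $P_n$. We write $\operatorname{diam}(P_n)$ for the diameter of this adjacency graph.

**Previous results.** Padberg and Rao [6] proved that the asymmetric travelling salesman polytope has diameter at most two. Grötschel and Padberg [2] conjectured the same for $P_n$. Rispoli [8] proved $\operatorname{diam}(P_n)\le 6$, and Rispoli and Cosares [9] proved $\operatorname{diam}(P_n)\le4$. To my knowledge this is still the best bound, even for large $n$; the conjecture is recorded as open in [1, 3, 5]. One difficulty is that deciding non-adjacency of two tours is NP-complete [7].

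Kafer, Pashkovich and Sanità [3] proved the conjectured bound for the *circuit diameter*. A circuit step may follow any potential edge direction, and may cross the interior of the polytope. They showed that the circuit diameter of $P_n$ is $1$ for $n\ge6$. That value is exact, so what remains is to obtain the conjectured bound using true edges. Upper bounds on circuit diameters, including Natura's recent strongly polynomial bound for all polyhedra [4], give no upper bound on the diameter.

**New results.**

**Theorem 1.** *For every $\varepsilon>0$ there is $n_0(\varepsilon)$ such that, for $n\ge n_0(\varepsilon)$ and any tours $R_1,R_2$ of $K_n$, at least $n^{(1-\varepsilon)n}$ tours are adjacent to both $R_1$ and $R_2$.*

There are fewer than $n^n$ tours, so the exponent is asymptotically optimal.

**Corollary 2.** *$\operatorname{diam}(P_n)=2$ for all sufficiently large $n$.*

*Proof.* Theorem 1 gives the upper bound. For the lower bound, let $R$ be the tour $(1,2,\dots,n)$ with $n\ge8$. Obtain $R'$ by swapping nodes $2,3$, obtain $R''$ by swapping $6,7$, and obtain $R'''$ by making both swaps. Then $\chi(R)+\chi(R''')=\chi(R')+\chi(R'')$, so $R$ and $R'''$ are not adjacent. ∎

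The threshold is effective but very large, and I do not compute it. The finitely many smaller values of $n$ are not settled here.

**Method.** We certify that $T$ is adjacent to $R$ by a process that starts at one edge and spreads through $R\cup T$ (Section 2). We must build one tour $T$ on which the processes for $R_1$ and $R_2$ both spread everywhere. A small *seed* starts both processes (Section 3). Gadgets called *brackets* compensate for the losses that the processes incur (Section 4). The remaining edges of $T$ are chosen to respect two independent random schedules (Sections 5 and 6).

Proving adjacency through the structure of the symmetric difference is classical [6, 9]. The use of subtour constraints to tie together different parts of the symmetric difference is borrowed from the circuit argument in [3]. The seed also absorbs the leftovers of an approximate construction, in the spirit of the absorbing method [10]. No result from these papers is needed in the proof.

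**Conventions.** Throughout, $n\ge10$. A *linear forest* is a spanning subgraph $F$ of $K_n$ whose components are paths, possibly single nodes. A node $v$ has $2-\deg_F(v)$ *slots*, so every component has exactly two slots. To *join* two slots is to add the edge between their nodes; this edge *fills* the two slots. Joining slots of different components gives another linear forest. If a tour $T$ contains $F$, each slot is filled by one edge of $T\setminus F$.

## 2. A certificate for adjacency

Let $R,T$ be tours and fix an edge $e^*\in T$, the *root*. The *locked* edges form the smallest subset of $R\cup T$ that contains $e^*$ and $R\cap T$ and is closed under the following rules.

* **(L1)** If both $R$-edges at a node are locked, or both $T$-edges at it are locked, then all edges of $R\cup T$ at that node are locked. We then call the node *locked*.
* **(L2)** If all edges of a subpath of $R$ are locked and an edge of $T$ joins its ends, then that edge is locked.
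* **(L3)** Suppose $s,x,y,z$ are consecutive on $R$ and $xz,yz\in T$. If $sx$ is locked, then so is the $T$-edge at $x$ other than $xz$.

**Lemma 3.** *If all edges of $T$ are locked, then $T=R$ or $T$ is adjacent to $R$.*

*Proof.* Assume $T\ne R$, and let $\Phi$ be the smallest face of $P_n$ containing both tours. Every tour $H$ in $\Phi$ satisfies $R\cap T\subseteq H\subseteq R\cup T$. For $e\in R\triangle T$ define an affine function $t_e$ by
$$t_e(x)=x_e\quad(e\in T\setminus R),\qquad t_e(x)=1-x_e\quad(e\in R\setminus T).$$
It is $0/1$-valued on tours, and equals $0$ at $R$ and $1$ at $T$. Two facts hold on $\Phi$.

First, the degree equation at a node $v$ reads
$$\sum_{e\in R\setminus T,\ e\ni v}t_e=\sum_{e\in T\setminus R,\ e\ni v}t_e,\tag{1}$$
and the two sums have equally many terms. Second,
$$t_e\le t_{e'}\text{ on }\Phi\quad\Longrightarrow\quad t_e=t_{e'}\text{ on }\Phi.\tag{2}$$
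Indeed, equality defines a face of $\Phi$ containing $R$ and $T$, and $\Phi$ is minimal.

Put $t=t_{e^*}$ if $e^*\notin R$. Otherwise let $t$ be any one of the functions $t_e$. Let $\Lambda$ consist of $R\cap T$ and all $e\in R\triangle T$ with $t_e=t$ on $\Phi$. Then $e^*\in\Lambda$. We check that $\Lambda$ is closed under the three rules.

For (L1), one side of (1) has all its terms equal to $t$. At a tour of $\Phi$ all terms are $0$ or $1$, so all terms on the other side also equal $t$.

For (L2), let $Q$ be the path and $e$ the edge joining its ends. We may assume $e\notin R$. Then $Q+e$ is a non-spanning cycle. A tour of $\Phi$ with $t=0$ contains $Q$ and hence omits $e$. Thus $t_e\le t$ on $\Phi$, and (2) gives $e\in\Lambda$.

For (L3), we have $yz\in R\cap T$, $xy\in R\setminus T$ and $xz\in T\setminus R$. No tour contains a triangle, so $t_{xz}\le t_{xy}$ on $\Phi$, and (2) gives equality. Let $e$ be the other $T$-edge at $x$. Either $e=sx$, or (1) at $x$ gives $t_e=t_{sx}$.

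Hence every locked edge lies in $\Lambda$. By the hypothesis and (L1), all edges of $R\cup T$ are locked. So the only tours in $\Phi$ are $R$ (where $t=0$) and $T$ (where $t=1$). ∎

From now on, fix tours $R_1,R_2$ and write $\{i,j\}=\{1,2\}$. For a tour $T$, *$i$-locked* means locked with respect to $R_i$ and $T$. The two values of $i$ may use different roots. A slot is $i$-locked if the edge filling it is.

The graph $G=R_1\cup R_2$ has maximum degree at most four. Two node sets are *separated* if they are disjoint and no edge of $G$ joins them. We apply this term to edges and paths through their node sets.

## 3. The seed

**Lemma 4.** *There is an absolute constant $C$ such that the following holds for every integer $w$ with $1\le w\le n/C$. There are a node set $Z$ with $|Z|\le Cw$, a linear forest $F_0$ with all its edges inside $Z$, and a set $U\subseteq Z$ of $w$ nodes of degree one in $F_0$, with this property. For every tour $T\supseteq F_0$ and each $i$, a root can be chosen so that:*

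*(a) the slot at each node of $U$ is $i$-locked;*

*(b) if all nodes outside $Z$ and all edges of $T\setminus F_0$ are $i$-locked, then all edges of $T$ are $i$-locked.*

The proof occupies this section. Consecutive integers denote consecutive nodes of the tour under discussion.

### 3.1 Nearly equal tours

Suppose $|R_1\setminus R_2|<n/10$. Then there are at least $\lfloor n/6\rfloor-n/10$ disjoint six-node paths common to both tours. Take $w$ of them and let $Z$ be their node set. On each, labelled $1,\dots,6$, put the edges $12,14,34,56$ into $F_0$. Join node $3$ of each path except the last to node $2$ of the next. Let $U$ consist of the nodes labelled $5$.

As root take the $T$-edge other than $12$ at node $2$ of the first path. Rule (L1) locks nodes $2$ and $3$. Rule (L2) locks the edge $14$. Then (L1) locks nodes $4$ and $5$. The edge from node $3$ to the next path is locked, so the argument repeats. Thus $U$ and all edges of $F_0$ are locked, which proves (a) and (b).

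For the rest of the section assume $|R_1\setminus R_2|=|R_2\setminus R_1|\ge n/10$.

### 3.2 Relays

An *$i$-relay* is a set $Y$ of consecutive nodes of $R_i$, together with an edge set $F_Y$, of one of two types.

* **Type A:** $Y=\{1,2,3,4\}$ and $F_Y=\{12,34\}$, where $23\notin R_j$ and at least one of $13,24$ is not in $R_j$.
* **Type B:** $Y=\{1,\dots,5\}$ and $F_Y=\{12,35,45\}$, where $02,13,24,35,57\in R_j$.

In both types, $F_Y$ consists of a path from $1$ to $2$ and a path from $3$ to $4$. The slot at $2$ is the *entry*, the slot at $3$ is the *exit*, and the slots at $1$ and $4$ are *spare*.

**Existence.** We claim that if $12\in R_i\setminus R_j$, then the nodes $0,\dots,8$ contain an $i$-relay. Suppose they contain none of type A. Call $\{s,s+1\}$ *crossed* if it is not in $R_j$ but $\{s-1,s+1\}$ and $\{s,s+2\}$ are. For $1\le s\le6$, the edge $\{s,s+1\}$ is then either crossed or in $R_j$.

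Suppose $1\le s\le4$, the edge $\{s,s+1\}$ is crossed, and $\{s+1,s+2\}\in R_j$. The $R_j$-neighbours of $s+1$ are then $s-1$ and $s+2$, and those of $s+2$ are $s$ and $s+1$. So $\{s+2,s+3\}$ is neither crossed nor in $R_j$, a contradiction. By induction, $12,23,34,45,56$ are all crossed. This gives a relay of type B.

**Properties.** For every tour $T\supseteq F_Y$:

* **(R1)** If the entry is $i$-locked, so is the exit.
* **(R2)** If the spare slots are $i$-locked, so are all edges of $F_Y$.
* **(R3)** If the spare slots and all $R_j$-edges leaving $Y$ are $j$-locked, so are all nodes of $Y$.

For (R1), node $2$ is locked, and hence so is the edge $23$. Now apply (L1) at node $3$ in type A, or (L3) to $2,3,4,5$ in type B.

For (R2), only the edge $35$ of type B is not in $R_i$. Node $4$ is locked by (L1), so (L2) applies to the path $3,4,5$.

For (R3) in type A, assume by symmetry that $13\notin R_j$. Every $R_j$-edge at $3$ leaves $Y$ or equals $34\in T$, so node $3$ is locked. Node $4$ is then locked through its $T$-edges. Every $R_j$-edge at $2$ leaves $Y$, ends at $4$, or equals $12\in T$. So node $2$ is locked, and then node $1$ is locked through its $T$-edges.

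In type B, rule (L1) locks the nodes $5,4,2,1,3$ in this order. It uses the $R_j$-edges at $5,2,3$ and the $T$-edges at $4,1$.

### 3.3 Amplifiers

An *$i$-amplifier* is a set $Y$ of consecutive nodes
$$c,\ a,\ (z),\ b,\ d,\ v_1,\dots,v_{2r+2}$$
of $R_i$, where $0\le r\le8$ and $z$ may be absent, together with
$$F_Y=\{ca,\ cd,\ bd,\ v_{2r+1}v_{2r+2}\}.$$
We require that $cb$ and $ad$ are not both in $R_j$, and that no edge of $R_j$ joins $\{v_{2r+1},v_{2r+2}\}$ to $\{a,b,c,d\}$.

**Existence.** Any 23 consecutive nodes contain an amplifier. One of the choices
$$(c,a,b,d)=(1,2,3,4),\quad(2,3,4,5),\quad(1,2,4,5)$$
meets the first requirement, since otherwise $R_j$ contains the five-cycle $1,3,5,2,4$. The set $\{a,b,c,d\}$ has at most eight $R_j$-neighbours, so one of the nine values of $r$ meets the second.

**Property.** For every tour $T\supseteq F_Y$:

* **(A)** If all slots of $F_Y$ in $Y$ and all $R_j$-edges leaving $Y$ are $j$-locked, so are all nodes of $Y$.

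To see this, note that nodes of $Y$ not met by $F_Y$ are locked through their $T$-edges. Then $v_{2r+1}$ and $v_{2r+2}$ are locked through their $R_j$-edges. Now all $R_j$-edges leaving $\{a,b,c,d\}$ are locked. By symmetry assume $cb\notin R_j$. Since $ca,cd,bd\in T$, rule (L1) locks $c,a,d,b$ in this order. It uses the $R_j$-edges at $c,d$ and the $T$-edges at $a,b$.

### 3.4 Assembly

A *terminal* is a $1$-relay $Y$ together with the set $Y'$ of its $R_2$-neighbours outside $Y$. Note that $|Y'|\le10$. A *piece* is a relay, an amplifier or a terminal.

We shall use $O(w)$ pairwise separated pieces. They can be chosen greedily if $C$ is large. Indeed, for each sort of piece there are at least $n/10$ edges of $G$ that have such a piece within bounded $G$-distance. As $G$ has bounded degree, each chosen piece rules out only $O(1)$ of these locations.

The set $Z$ is the union of the pieces. The forest $F_0$ consists of their edge sets $F_Y$ and the connecting edges described next.

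For each $i$ take one *initial* $i$-relay. The root for $i$ is the edge filling its entry. We maintain a *pool* of unfilled slots that are $i$-locked in every tour containing the edges chosen so far. By (R1), pool $i$ can start with the entry and exit of the initial relay.

To *feed* a slot from pool $i$, take a new $i$-relay, called a *connector*. Remove a slot from the pool and join it to the connector's entry. Join the connector's exit to the slot being fed. By (R1), both connecting edges are $i$-locked.

The spare slots of connectors are never filled in $F_0$. Each connecting edge therefore leads, along a path of a connector, to a node of degree one. So it lies on no cycle, and $F_0$ is a linear forest.

**Enlarging a pool.** If pool $i$ has at least two slots, a new $i$-amplifier increases its size by one, as follows.

1. If $z$ is absent, feed the slot at $a$. Then $a$ and $b$ are locked; put the slot at $b$ into the pool. If $z$ is present, feed both its slots. Then $z,a,b$ are locked; put the slots at $a,b$ into the pool. In both cases (L2) locks $cd$, and so $c,d$ are locked.
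2. For $s=1,\dots,r$, feed both slots at $v_{2s}$. This locks $v_{2s}$, and then $v_{2s-1}$ through its $R_i$-edges. Put both slots at $v_{2s-1}$ into the pool.
3. Now $v_{2r+1}$ is locked through its $R_i$-edges. Put its slot into the pool.

This uses at most 18 connectors, and all edges of the amplifier's set $F_Y$ become $i$-locked.

**Proof of (a).** Enlarge both pools to $22w$ slots and take $w$ terminals. In each terminal, feed the entry from pool $1$. Feed its two spare slots and all slots in $Y'$ from pool $2$. The exit is $1$-locked by (R1). The nodes of $Y'$ are $2$-locked, so all of $Y$ is $2$-locked by (R3). Let $U$ be the set of exit nodes of the terminals. This proves (a).

**Proof of (b).** Assume the hypothesis of (b) for $i$. Since the pieces are separated, every $R_i$-edge leaving a piece ends outside $Z$ and is $i$-locked.

The connecting edges at $i$-connectors are $i$-locked by construction. Those at $j$-connectors are $i$-locked by (R3), because the spare slots are filled by edges of $T\setminus F_0$. Hence all edges of $T$ outside the sets $F_Y$ are $i$-locked.

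It remains to check the sets $F_Y$. For a relay that is itself a piece, use (R2) or (R3). For a $j$-amplifier use (A); the $i$-amplifiers were treated above. For a terminal use (R2) if $i=1$; the case $i=2$ was treated above. This proves Lemma 4. ∎

## 4. Layouts, brackets and a colouring

An *$i$-layout* is a partition of the nodes into subpaths of $R_i$, called *$i$-blocks*, together with a set of nodes called *$i$-sources*. No two $i$-sources may be adjacent on $R_i$, and no $i$-source may be an end of a block. All other nodes are *$i$-sinks*. Thus both $R_i$-neighbours of a source are sinks of the same block, and a one-node block is a sink.

An *$i$-bracket* is a subpath $c,a,\dots,b,d$ of an $i$-block in which $a$ and $b$ are distinct $i$-sources. Its *corners* are $a,b,c,d$, and its *bracket edges* are $ca,cd,bd$. A family of brackets is *laminar* if their corner sets are disjoint and any two of the subpaths are disjoint or nested.

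**Lemma 5.** *Let a tour $T$ contain the bracket edges of a laminar family of $i$-brackets in an $i$-block $B$. Suppose every other $T$-edge at a sink of $B$ is $i$-locked. Then every node of $B$ is $i$-locked.*

*Proof.* Sinks that are not corners are locked by (L1). Treat the brackets from the inside out. When we reach $c,a,\dots,b,d$, all sinks between $a$ and $b$ are locked. Every $R_i$-edge between $a$ and $b$ meets one of these sinks, and $ca,bd\in R_i\cap T$. So (L2) locks $cd$, and (L1) locks $c$ and $d$. In the end all sinks are locked, and then (L1) locks the sources. ∎

The next lemma will let us place $1$-brackets at no cost to the process for $R_2$.

**Lemma 6.** *Let $0<\delta<1$. After possibly exchanging $R_1$ and $R_2$, there are $m\in\{\delta n,n/3\}$ and a colouring $f$ of the nodes by $\mathbb Z_2$ such that at least $m$ edges of $R_1$ are bichromatic and at most $3\delta m+1$ edges of $R_2$ are monochromatic.*

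*Proof.* Let $f_i$ be a colouring with at most one monochromatic edge of $R_i$. If at least $\delta n$ edges of $R_1$ are bichromatic under $f_2$, take $f=f_2$ and $m=\delta n$.

Otherwise, each of $f_1$ and $f_1+f_2$ has at most $\delta n+1$ monochromatic edges of $R_1$. At least $n-1$ edges of $R_2$ are bichromatic under $f_2$, and each of these is bichromatic under exactly one of $f_1$ and $f_1+f_2$. So one of these two colourings has at least $n/3$ bichromatic edges of $R_2$. Take it as $f$, exchange the tours, and put $m=n/3$. ∎

## 5. Construction of the common neighbour

Fix a large integer $q$, and let $n$ be sufficiently large in terms of $q$. **All constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ are absolute.** The notation $o(n)$ refers to $n\to\infty$ with $q$ fixed.

Apply Lemma 6 with $\delta=q^{-12}$, and put
$$u=q^{-12}m,\qquad w=\lceil qu\rceil,\qquad h=\lceil q^2u\rceil,\qquad k=\lceil n/u\rceil,\qquad K=q^3.$$
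We have $q^{-24}n\le u\le q^{-12}n$. So $k$ is bounded in terms of $q$, and any term $o(n)$ is eventually smaller than $u$.

Apply Lemma 4 to obtain $Z,F_0,U$, with $|U|=w$ and $|Z|=O(qu)$.

### Step 1. The layout and brackets for $R_2$

Delete from $R_2$ all edges meeting $Z$ and all monochromatic edges. Delete $O(u)$ further edges so that every remaining path has at most $k$ nodes. These paths are the $2$-blocks. There are $O(qu)$ of them, and each node of $Z$ is a block by itself.

The $2$-sources are the nodes of colour $1$ that are not ends of blocks. Their number is at least $n/2-O(qu)$.

There are at least $n/14-O(qu)$ disjoint 14-node subpaths of blocks that avoid block ends. Greedily choose $h$ of them, pairwise separated and separated from $Z$. This is possible because $Z$ rules out $O(qu)$ paths, each chosen path rules out $O(1)$, and $h=O(q^{-10}n)$.

In each chosen path, let $c$ be the first sink and $a$ the next node. After $a$, the path contains five disjoint pairs consisting of a source $b$ followed by a sink $d$. None is joined to $\{c,a\}$ by $R_2$, and at most four are joined to it by $R_1$. Choose a pair $bd$ separated from $ca$. This gives $h$ disjoint $2$-brackets.

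Put $Z_2=Z$, and let $Z_1$ consist of $Z$ and the corners of these brackets. Then $|Z_1|=O(q^2u)$.

### Step 2. The layout and candidate brackets for $R_1$

Delete from $R_1$ all edges meeting $Z_1$, and $O(u)$ further edges, to obtain $O(q^2u)$ paths with at most $k$ nodes each. These are the $1$-blocks. Each node of $Z_1$ is a block by itself.

Call an edge of $R_1$ *usable* if it is separated from $Z_1$, contains no end of a $1$-block, and joins a $2$-source to a $2$-sink. All but $O(q^2u)$ of the bichromatic edges of $R_1$ are usable. Since $m=q^{12}u$, there are at least $m/2$ usable edges.

Orient $R_1$ so that at least half of them point from a $2$-source to a $2$-sink. Among these, greedily choose a set $E^*$ of $\Omega(m)$ pairwise separated edges.

Consider a $1$-block containing $\ell$ edges of $E^*$. If $\ell<4$, make every second interior node a $1$-source. If $\ell\ge4$, proceed as follows.

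* Choose a node $z$ strictly between the first $\lfloor\ell/2\rfloor$ of these edges and the remaining ones. It exists because the edges are separated.
* On each side of $z$, select $\lfloor\ell/4\rfloor$ edges of $E^*$ whose positions along the block have the same parity.
* Make $z$ and the ends of the block sinks. On each side of $z$, let the other nodes alternate between sources and sinks. Do this so that the heads of the selected edges before $z$, and the tails of the selected edges after $z$, are sources.
* Pair the selected edges $ca$ before $z$ with the selected edges $bd$ after $z$, working outwards from $z$.

Over all blocks, this gives a laminar family of at least $|E^*|/4-O(q^2u)=\Omega(m)$ $1$-brackets. Keep $N=\Theta(m)$ of them and call them *candidates*. The number of $1$-sources is at least $n/2-O(q^2u)$.

In a candidate $c,a,\dots,b,d$, the tails $c,b$ are $2$-sources and the heads $a,d$ are $2$-sinks. Therefore
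$$\text{each bracket edge of a candidate joins a 2-source to a 2-sink.}\tag{3}$$

### Step 3. Random times

Make the following choices uniformly and independently.

* Each $1$-block receives a *time* $\sigma\in\{0,\dots,k-1\}$.
* Each $2$-block receives a *class* $\kappa\in\{0,\dots,K-1\}$ and a number $\rho\in\{0,\dots,k-1\}$. Its *time* is $\tau=\kappa k+\rho$.

Suppose the corners of a candidate lie in $r\le4$ distinct $2$-blocks. Toss an independent coin with success probability $K^{r-4}$. The candidate is *active* if the coin succeeds and these $r$ blocks have the same class. Thus each candidate is active with probability exactly $K^{-3}$. Let $g$ be the number of active candidates.

Let $F$ consist of $F_0$, the bracket edges of the $2$-brackets, and the bracket edges of the active candidates. Each bracket contributes a path $a,c,d,b$. These paths are disjoint from each other and from $Z$, so $F$ is a linear forest.

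The slots of $F$ at $U$ are *universal*, and all others are *ordinary*. An ordinary slot is an *$i$-output* if its node is an $i$-source, and an *$i$-input* otherwise. It is *urgent* if its node is an $R_2$-neighbour of a corner $c$ or $b$ of an active candidate. Urgent slots are $2$-inputs, and there are at most $8g$ of them.

The *kind* of an ordinary slot records whether it is a $1$-input, whether it is a $2$-input, and whether it is urgent. Its *cell* is the pair $(\sigma,\tau)$ of times of the two blocks containing its node. There are at most eight kinds and $M=k^2K$ cells. Let $n_\alpha$ be the number of slots of kind $\alpha$.

**Claim 7.** *For some outcome, $g=\Theta(q^3u)$ and every cell contains at least $n_\alpha/M-\eta$ slots of each kind $\alpha$, where $\eta=2n^{2/3}$.*

*Proof.* We have $\mathbb E g=N/K^3=\Theta(q^3u)$.

A common cyclic shift of all $\sigma$, of all $\kappa$, or of all $\rho$ preserves the distribution. It does not change the active candidates or the kind of any slot. These shifts act transitively on the cells. Hence the expected number of slots of kind $\alpha$ is the same in every cell.

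Each such count is a sum over the nodes of variables in $[0,2]$. The variable for $v$ depends only on the two blocks of $v$ and on the activity of candidates with a corner equal or $R_2$-adjacent to $v$. So it depends on $O(1)$ of the independent choices. Each choice affects $O(k)$ of the variables, because blocks have at most $k$ nodes and candidates have disjoint corner sets. The variance of the count is therefore $O(kn)$. The same holds for $g$.

By Chebyshev's inequality, with probability tending to one, $g$ and all of the at most $8M$ counts are within $n^{2/3}$ of their expectations. This gives the claim. ∎

Fix such an outcome. Then $|F|=O(q^3u)$.

**Claim 8.** *For each $i$, there are at least as many $i$-outputs as $i$-inputs.*

*Proof.* Let $S_i$ be the set of $i$-sources. Universal slots lie at sinks, so the number of outputs minus the number of inputs is at least
$$4|S_i|-2n+\sum_{v\notin S_i}\deg_F(v)-\sum_{v\in S_i}\deg_F(v).$$
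Consider the contributions to the last two terms. Edges inside $Z_i$ contribute a nonnegative amount, since all nodes of $Z_i$ are $i$-sinks. Each $i$-bracket used in $F$ contributes $4-2=2$. For $i=1$ there are no other edges. For $i=2$, the active candidates contribute zero by (3).

So the difference is at least $2g-O(q^2u)$ for $i=1$, and at least $2h-O(qu)$ for $i=2$. Both are positive when $q$ is large. ∎

### Step 4. Completing the tour

We extend $F$ to a tour $T$ with the following property.

> **(∗)** Every $i$-input is joined either to a universal slot or to an $i$-output in an $i$-block of smaller time. Every urgent slot is joined either to a universal slot or to a $2$-output in a $2$-block of smaller class.

**Pairing without times.** Let $n_{++},n_{+-},n_{-+},n_{--}$ count the ordinary slots, where the $i$-th sign is $+$ for $i$-outputs and $-$ for $i$-inputs. Claim 8 says that
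$$n_{++}\ge n_{--}+|n_{+-}-n_{-+}|.$$
Pair $+-$ slots with $-+$ slots as far as possible. Pair the rest of these, and all $--$ slots, with $++$ slots. Pair the remaining $++$ slots with each other. At most one slot is unpaired, and no pair contains two $i$-inputs for either $i$.

Order each pair arbitrarily, and let $x_{\alpha\beta}$ be the number of pairs with kinds $(\alpha,\beta)$. We use only these numbers, not the pairs themselves.

**Forming groups.** For each $(\alpha,\beta)$ and each cell, reserve a *first group* of slots of kind $\alpha$ and a *second group* of slots of kind $\beta$ in that cell. Both groups have size
$$\max\{0,\lfloor x_{\alpha\beta}/M-\eta\rfloor\}.$$
By Claim 7, all groups can be chosen disjoint. Only $o(n)$ ordinary slots lie in no group.

**Coupling groups.** Put $\lambda_1(\alpha)=1$ if $\alpha$ is a kind of $1$-input, and $\lambda_1(\alpha)=0$ otherwise. Put $\lambda_2(\alpha)=k$ for urgent kinds, $\lambda_2(\alpha)=1$ for the other kinds of $2$-input, and $\lambda_2(\alpha)=0$ otherwise.

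For each $(\alpha,\beta)$ with $x_{\alpha\beta}>0$, couple the first group in cell $(\sigma,\tau)$ with the second group in cell
$$\bigl(\sigma+\lambda_1(\beta)-\lambda_1(\alpha),\ \ \tau+\lambda_2(\beta)-\lambda_2(\alpha)\bigr),$$
provided that this cell exists. For each $i$, at least one of $\lambda_i(\alpha),\lambda_i(\beta)$ is zero. Hence any join between coupled groups respects (∗).

If neither kind is urgent, at most a fraction $2/k$ of the groups for $(\alpha,\beta)$ are uncoupled. Otherwise the fraction is at most $1/k+1/K$, and all groups for such pairs of kinds together contain at most $16g$ slots. So the number of slots in uncoupled groups is
$$O(n/k+g/K)=O(u).$$

**Joining.** Treat the couples one at a time. While at least two slots remain in each group, take the next slot of the first group in a fixed order. Join it to a slot of the second group that lies on a different path of the current forest. At most one slot is forbidden, so this is always possible.

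At most two slots per couple remain, and the number of couples is bounded in terms of $q$. Altogether $O(u)$ ordinary slots are now unfilled. Since $w\ge qu$ and $q$ is large, there are at most $w-2$ of them.

Join each of these in turn to an unfilled universal slot on a different path. At least two universal slots are available at every step, so this is possible. Now only universal slots remain. Join the remaining paths cyclically into a tour $T$. It satisfies (∗).

## 6. Proof of Theorem 1

Let $T$ be any tour obtained in Step 4, and choose the roots as in Lemma 4. By Lemma 4(a), all universal slots are $1$-locked and $2$-locked. Recall that no $i$-source lies in $Z_i$.

**All nodes outside $Z$ are $1$-locked.** We first treat the $1$-blocks outside $Z_1$, by induction on time. Let $B$ be such a block. A $T$-edge at a sink of $B$ is either a bracket edge of an active candidate in $B$, or it fills a $1$-input there. In the second case it is $1$-locked, by (∗) and induction. Lemma 5 now locks $B$.

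Next let $x\in Z_1\setminus Z$. Then $x$ lies on an edge $ca$ or $bd$ of a $2$-bracket. By Step 1, these edges are pairwise separated and separated from $Z$. So each $R_1$-edge at $x$ either ends outside $Z_1$, or is that same edge and lies in $R_1\cap T$. Rule (L1) locks $x$.

**All nodes outside $Z$ are $2$-locked.** Again use induction on time. Let $B$ be a $2$-block outside $Z$, of class $\kappa$. By (∗) and induction, the edges filling $2$-inputs in $B$ are $2$-locked. To apply Lemma 5, it remains to check the bracket edges of active candidates that meet a sink of $B$.

By (3), the other end $x$ of such an edge is a $2$-source, namely the corner $c$ or $b$. Its $2$-block has class $\kappa$, because the candidate is active. We show that both $R_2$-edges $xy$ at $x$ are locked.

If $xy$ is the edge of $E^*$ containing $x$, then it lies in $R_2\cap T$. Otherwise, by the separation conditions of Step 2, $y$ lies neither in $Z_1$ nor on an edge of $E^*$. So $y$ has two slots, and both are urgent. Moreover, $y$ lies in the $2$-block of $x$. By (∗), each slot at $y$ is joined to a universal slot or to a $2$-source of class less than $\kappa$. Such sources have smaller time than $B$, so they are locked by induction. Hence $y$ is locked, and so is $xy$.

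Rule (L1) now locks $x$, and with it the bracket edge in question. Lemma 5 locks $B$.

**Adjacency.** Fix $i$. An edge of $T\setminus F_0$ with an end outside $Z$ is $i$-locked by the above. An edge of $T\setminus F_0$ with both ends in $Z$ fills two slots of $F$, neither of which is an $i$-output. By (∗), one of them is universal, so this edge is also $i$-locked.

By Lemma 4(b), all edges of $T$ are $i$-locked. By Lemma 3, $T$ equals or is adjacent to $R_i$. This holds for both $i=1$ and $i=2$.

**Counting.** Let the nonempty couples of Step 4 have group sizes $y_1,\dots,y_J$, where $J\le64M$. The number of joins made within couples is
$$D=\sum_{s=1}^J(y_s-1)\ \ge\ n-|F|-O(w)\ \ge\ \bigl(1-O(q^{-9})\bigr)n.$$
When $r\ge2$ slots remain in each group of a couple, there are at least $r-1$ choices for the next join. So the number of different sequences of choices is at least
$$\prod_{s=1}^J(y_s-1)!\ \ge\ \frac{D!}{J^{D}}.$$

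Different sequences give different pairings of the slots of $F$. A tour arises from at most $2^n$ such pairings, since each node has at most two slots. Discarding $R_1$ and $R_2$ themselves, we obtain at least
$$\frac{D!}{2^nJ^D}-2\ \ge\ n^{(1-O(q^{-9}))n-o(n)}$$
common neighbours. Given $\varepsilon>0$, this is at least $n^{(1-\varepsilon)n}$ once $q$, and then $n$, are large enough. All estimates are uniform in $R_1$ and $R_2$. ∎
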